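# Hyperbolic knots with meridians longer than four

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that the meridian of a hyperbolic knot in $S^3$ has length at most $4$ on the maximal cusp. We disprove this by constructing knots whose meridian lengths converge to $5$. We also prove that every meridian has length less than $5.995$, so the 6-theorem is not asymptotically sharp for knots. The same upper bound holds for all finite and reducible Dehn fillings.

## 1. Introduction

For a hyperbolic knot $K\subset S^3$, let $m(K)$ be the Euclidean length of the meridian on the boundary of the maximal cusp.

**Previous results.** The 6-theorem of Agol [1] and Lackenby [9] gives $m(K)\le 6$. Adams, Colestock, Fowler, Gillam and Katerman [2] improved this to $6-7/c$, where $c$ is the crossing number. To my knowledge, no uniform bound below $6$ was known.

Agol [1, §7] and Purcell [13] constructed knots with $m(K)\to4$ from below. It has been conjectured that $m(K)\le4$ always holds; see [8, §1] for the statement and [13] for evidence.

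Longer slopes were known in related settings. Goerner [7] found a link in $S^3$ whose meridians have length $\sqrt{21}\approx4.58$. Hoffman and Purcell [8] found small Seifert fibered slopes with lengths tending to $5$, and reducible multi-slopes with lengths tending to $10/\sqrt3$. Dunfield [5, §4.3] found finitely many slopes longer than $4$ whose fillings have finite fundamental group. He asked whether they extend to a family with lengths tending to $5$.

**New results.**

**Theorem A.** *There are hyperbolic knots $K_n\subset S^3$ with $m(K_n)\to5$. In particular, the conjecture that $m(K)\le 4$ is false.*

**Theorem B.** *Let $M$ be an orientable cusped hyperbolic 3-manifold of finite volume. Choose disjoint embedded open cusp neighborhoods and a slope on each cusp. Suppose that the filled manifold is reducible, or that the core of some filling torus has finite order in its fundamental group. Then one of the slopes has length at most $6-\frac{2}{357}$.*

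Together these give
$$5\ \le\ \sup_K m(K)\ \le\ 6-\tfrac2{357}\ <\ 5.995 .$$
We do not determine the supremum. Theorem B also does not reach the value $10/\sqrt3$ conjectured in [8] for reducible fillings.

**Method.** Theorem A starts from the idea of Feller, Sisto and Viaggi [6]. They treat high powers of a Dehn twist as long Dehn fillings of one fixed manifold, the double of a pared handlebody with totally geodesic boundary. Its cusp torus is a union of flat annuli, so slope lengths can be read off exactly. The curve $\beta$ that crosses the annuli has length at most $4$. The meridians in [13] are of this type and obey the same bound. The curve $\alpha$ that goes around the annuli is not subject to it.

We make $\alpha$ the meridian. To do so, we glue the geodesic boundary of a pared handlebody to itself instead of doubling it. Thirty-two annuli of circumference $5$ then join into one cusp. The other cusps form two families of parallel curves in $S^3$, and Dehn twisting along annuli between these curves produces the knots.

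We build the pared handlebody from octahedra, as in Costantino, Frigerio, Martelli and Petronio [4]. The gluing pattern was suggested by the graph manifold fillings of the Whitehead sister link [10]. Sections 2 and 3 prove Theorem A. Section 4 is independent of them and proves Theorem B. All calculations can be checked by hand.

## 2. A manifold made of 32 octahedra

### 2.1. Two permutations

Permutations act on the right, so $ab$ means "first $a$, then $b$". On the 32-element set $\Omega=\{P_j,Q_j,R_j,S_j: j\in\mathbb Z/8\}$ define:

| | $P_j$ | $Q_j$ | $R_j$ | $S_j$ |
|---|---|---|---|---|
| $a$ | $P_{j+2}$ | $R_j$ | $S_j$ | $Q_j$ |
| $b$ | $Q_{j-2}$ | $R_{j+2}$ | $P_{j+3}$ | $S_{j+1}$ |
| $x=ab$ | $Q_j$ | $P_{j+3}$ | $S_{j+1}$ | $R_{j+2}$ |

Both $x^2$ and $b^3$ preserve the letter and add $3$ to the subscript. So this is a transitive action of the trefoil group
$$G=\langle a,b\mid aba=b^2\rangle .$$
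The element $z=x^2=b^3$ is central in $G$.

There are ten $a$-orbits: $P_{\rm ev}=\{P_0,P_2,P_4,P_6\}$, $P_{\rm odd}=\{P_1,P_3,P_5,P_7\}$, and the eight sets $O_j=\{Q_j,R_j,S_j\}$.

### 2.2. The triangulation

For each $i\in\Omega$ take a tetrahedron $\Delta_i$ with vertices $0,1,2,3$. Matching vertices in the order written, glue

- face $012$ of $\Delta_i$ to face $013$ of $\Delta_{ia}$;
- face $023$ of $\Delta_i$ to face $231$ of $\Delta_{ib}$.

Both gluings extend to odd permutations of $\{0,1,2,3\}$, so the resulting complex $X$ is oriented. The maps $\Delta_i\to\Delta_{iz}$ define an orientation-preserving automorphism of $X$, which we also call $z$.

There are two kinds of oriented edges in $X$.

**U-edges.** For each $a$-orbit $O$, the edges $01$ of the $\Delta_i$ with $i\in O$ form one edge. Call its tail end $t(O)$ and its head end $h(O)$.

**K-edges.** For each $i\in\Omega$ there is an edge $e_i$ of degree five, formed by
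$$02\subset\Delta_i,\quad 03\subset\Delta_{ia},\quad 21\subset\Delta_{iab},\quad 31\subset\Delta_{iaba}=\Delta_{ib^2},\quad 23\subset\Delta_{ib}. \tag{1}$$
Call its tail end $t(i)$ and its head end $h(ix)$.

The ends of edges are the vertices of the vertex links. Let $i$ lie in the $a$-orbit $O$. From (1) and the identity $bab=a^{-1}z$ we read off the link triangles:

| corner | vertices of the link triangle |
|---|---|
| vertex $0$ of $\Delta_i$ | $t(O),\ t(ia^{-1}),\ t(i)$ |
| vertex $2$ of $\Delta_{ix}$ | $t(i),\ h(iz),\ t(ia)$ |
| vertex $3$ of $\Delta_{ib^2}$ | $h(ia^{-1}z),\ t(i),\ h(iz)$ |
| vertex $1$ of $\Delta_{iz}$ | $h(Oz),\ h(ia^{-1}z),\ h(iz)$ |

As $i$ runs over $O$, these triangles form a simplicial 2-sphere $L_O$. It is an antiprism band with zigzag cycle
$$\dots,\ t(i),\ h(iz),\ t(ia),\ h(iaz),\ \dots,$$
capped by two cones with poles $t(O)$ and $h(Oz)$. Thus $X$ is a closed 3-manifold with ten vertices, whose links are the spheres $L_O$. Let $X^*$ be obtained from $X$ by truncating all vertices, so that $\partial X^*=\bigsqcup_O L_O$.

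### 2.3. Gluing the boundary

Mark five of the orbits, and assign an integer $k$ to each:
$$k=1\ \text{ for } P_{\rm ev},\,O_0,\,O_2;\qquad k=0\ \text{ for } O_4,\,O_6 .$$
For a marked orbit $O$, define $\varphi_O:L_O\to L_{Oz^{-1}}$ by
$$t(O)\mapsto h(O),\qquad h(Oz)\mapsto t(Oz^{-1}),$$
$$t(i)\mapsto h(ia^k),\qquad h(iz)\mapsto t(ia^{k+1}z^{-1})\qquad(i\in O).$$

This map is $z^{-1}$ followed by the rotary reflection that exchanges the poles and moves the zigzag forward by $2k+1$ steps. Hence it is simplicial and reverses orientation.

The five maps $\varphi_O$ pair up all ten spheres. Gluing by them turns $X^*$ into a closed oriented 3-manifold $Z$. In $Z$, the K-edges close up to a link $K$ and the U-edges close up to a link $U$.

**Lemma 1.** *$K$ is connected.*

*Proof.* The gluing identifies $h(i)$ with $t(c(i))$, where $c=a^{-k}$ on a marked orbit $O$ and $c=a^{k+1}z^{-2}$ on $Oz$. Note that $z^{-2}$ adds $2$ to subscripts. So $c(P_j)=P_{j-2}$ for all $j$, and:

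| $j$ | $c(Q_j)$ | $c(R_j)$ | $c(S_j)$ |
|---|---|---|---|
| $0,2$ | $S_j$ | $Q_j$ | $R_j$ |
| $4,6$ | $Q_j$ | $R_j$ | $S_j$ |
| $3,5$ | $S_{j+2}$ | $Q_{j+2}$ | $R_{j+2}$ |
| $7,1$ | $R_{j+2}$ | $S_{j+2}$ | $Q_{j+2}$ |

The edge following $e_i$ along $K$ is $e_{c(ix)}$. The permutation $i\mapsto c(ix)$ is the 32-cycle
$$\begin{aligned}(&P_0\ S_0\ Q_2\ P_3\ S_5\ S_1\ Q_5\ P_6\ Q_6\ P_7\ R_1\ R_2\ R_5\ S_6\ Q_0\ P_1\\ &R_3\ S_4\ R_6\ Q_1\ P_2\ S_2\ R_4\ R_7\ R_0\ Q_3\ P_4\ Q_4\ P_5\ S_7\ S_3\ Q_7).\qquad\square\end{aligned}$$

**Lemma 2.** *The manifold $M=Z\setminus(K\cup U)$ has a complete hyperbolic metric of finite volume. When the cusp of $K$ is expanded until it touches itself, the meridian of $K$ has length exactly $5$.*

*Proof.* Remove from a truncated tetrahedron what remains of its six original edges. The result is combinatorially an ideal octahedron. Four faces come from faces of the tetrahedron and four are truncation triangles, in a checkerboard pattern.

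Realize each of the 32 pieces as a regular ideal octahedron, for instance the one with vertices $\infty,0,1,\mathrm i,1+\mathrm i,\frac{1+\mathrm i}2$. Its dihedral angles are $\pi/2$. Take the horoball of height $1$ at $\infty$ and its images under the symmetries of the octahedron. These six horoballs have disjoint interiors and are tangent along each edge. Each meets only the faces at its own vertex, and its cross-section is a unit square.

Realize all face identifications by isometries of ideal triangles. They match the horoballs, because the horoballs cut each face in its unique triple of mutually tangent horodiscs.

Every octahedron edge is an edge of some $L_O$. It lies on two octahedra in $X^*$, and hence on four in $M$, counted with multiplicity. So the angle around it is $2\pi$. There is no shearing, since the tangency points match. The squares fit together into closed horospherical tori, so the metric is complete.

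Around each K-edge, five unit squares form a flat annulus of circumference $5$ and height $1$ with geodesic boundary. By Lemma 1, these 32 annuli are stacked into a single torus. The core of an annulus is a meridian of $K$ and is a Euclidean geodesic of length $5$. This cusp neighborhood has embedded interior. It touches itself because the adjacent edges $02$ and $03$ of a tetrahedron are both K-edges. $\square$

## 3. Filling to the 3-sphere

Let $E$ be $X^*$ with thin open neighborhoods of the U-edges removed. The K-edges are not removed. The boundary of $E$ consists of annuli of two kinds:

- *tubes*, one around each U-edge;
- *link annuli*, each a sphere $L_O$ minus two polar discs.

The tube of $O$ joins the link annuli in $L_O$ and $L_{Oz^{-1}}$. Therefore $\partial E$ consists of two tori. The torus $T_P$ has two tubes, from $P_{\rm ev}$ and $P_{\rm odd}$. The torus $T_Q$ has eight, from the $O_j$. Let $\tau_P$ and $\tau_Q$ be the slopes of the cores of the tubes.

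**Lemma 3.** *There are slopes $\sigma_P\subset T_P$ and $\sigma_Q\subset T_Q$, meeting $\tau_P$ and $\tau_Q$ once respectively, such that $E(\sigma_P,\sigma_Q)\cong S^3$.*

*Proof.* Construct $E_0$ in the same way as $E$, but from a single tetrahedron, with $a$ and $b$ acting trivially. Its dual spine has one vertex, two edges $a,b$, and one 2-cell, attached along $abab^{-2}$ by (1). So $\pi_1E_0=G$. The natural map $E\to E_0$ is the covering associated with $\Omega$. Hence $\pi_1E=\Lambda:=\operatorname{Stab}_G(P_0)$.

*The slopes.* The torus $\partial E_0$ consists of one tube and one link annulus. Put the base point on the tube, whose core is the loop $a$. A second loop on $\partial E_0$ runs along the tube to the triangle at vertex $0$. It then crosses the faces $023$, $012$, $023$, passing through the triangles at vertices $2,3,1$, and returns along the tube. This loop represents $bab=a^{-1}z$ and crosses the core of the tube once. So $a,z$ is a basis of $\pi_1\partial E_0$.

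The groups $\pi_1T_P$ and $\pi_1T_Q$ are the stabilizers of $P_0$ and $Q_0$ in $\pi_1\partial E_0$. They have bases $(az^2,z^8)$ and $(a^3,z^8)$ respectively. We have $\tau_P=a^4=(az^2)^4z^{-8}$ and $\tau_Q=a^3$. Put
$$\sigma_P=az^2,\qquad \sigma_Q=a^6z^{-8}.$$
Then $(\sigma_P,\tau_P)$ and $(\sigma_Q,\tau_Q)$ are bases, as required. Since $P_0x=Q_0$, the two fillings kill the elements
$$u:=az^2\qquad\text{and}\qquad y^2z^{-8}$$
of $\Lambda$, where $y:=xa^3x^{-1}$.

*Generators of $\Lambda$.* The group $G=\langle a,x\rangle$ permutes the four letters $P,Q,R,S$. Let $\Lambda'$ be the stabilizer of the letter $P$. With the transversal $1,x,xa,xa^2$, its nontrivial Schreier generators are
$$a,\qquad y,\qquad z,\qquad f:=xaxa^{-2}x^{-1},\qquad xa^2xa^{-1}x^{-1}=zf^{-1}.$$

Since $f=(xa^2)\,b\,(xa^2)^{-1}$, we have $f^3=z$. Substituting $b=a^{-1}x$ in $z^2b^{-2}=zb$ gives $xaxa=za^{-1}x$. Hence $f=za^{-1}y^{-1}$, that is,
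$$y=f^2a^{-1}.$$
So $\Lambda'=\langle a,f\rangle$.

The elements $a,f,z$ add $2,1,3$ respectively to the subscript of $P_j$. Thus $u$ and $g:=f^8$ lie in $\Lambda$. We have $a=uz^{-2}$ and $f=g^{-1}z^3$, and $z$ is central. So every element of $\Lambda'$ has the form $\gamma z^p$ with $\gamma\in\langle u,g\rangle$. Such an element fixes $P_0$ only if $8\mid p$, and $z^8=g^3$. Therefore $\Lambda=\langle u,g\rangle$.

*The filling.* We have $y=gu^{-1}$. Once $u$ is killed, the element $y^2z^{-8}$ becomes $g^2g^{-3}=g^{-1}$. So the closed manifold $E(\sigma_P,\sigma_Q)$ is simply connected. It is $S^3$ by Perelman's solution of the Poincaré conjecture [11]. $\square$

Let $Y$ be the exterior of $U$ in $Z$. It contains the knot $K$.

**Lemma 4.** *The manifold $Y$ has seven boundary tori. It has a sequence of Dehn fillings $Y_n\cong S^3$, $n\ge1$, such that on each boundary torus the filling slopes for different $n$ are distinct.*

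*Proof.* We obtain $Y$ from $E$ by gluing the link annuli in pairs. Write a boundary torus of $E$ as $C\times S^1$, where $C$ is a circle and each tube or link annulus is an arc of $C$ times $S^1$.

The map $\varphi_O$ glues the two link annuli adjacent to the tube of $O$. It sends $t(O)$ to $h(O)$, so it matches the two boundary circles of that tube and reverses the $C$-direction. Since it reverses orientation, it preserves the $S^1$-direction. It is therefore isotopic to a product of a map of arcs with the identity of $S^1$.

So the collar $(C\times[0,1])\times S^1$ of this torus becomes a product $F\times S^1$ in $Y$. Here $F$ is obtained from an annulus by folding together pairs of consecutive arcs on its outer boundary. The surface $F$ is planar, and each fold adds one outer boundary circle. There is one fold for $T_P$ and there are four for $T_Q$. Thus
$$Y\cong E\cup_{T_P}(F_P\times S^1)\cup_{T_Q}(F_Q\times S^1),$$
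where $F_P$ has two outer boundary circles and $F_Q$ has five. On the inner tori, the $S^1$-fibers have slopes $\tau_P$ and $\tau_Q$.

A map $F\to S^1$ can have any prescribed degrees on the boundary circles, provided they sum to zero. Since $\sigma_P$ and $\sigma_Q$ meet the fibers once, there are sections of $F_P\times S^1$ and $F_Q\times S^1$ whose inner boundaries have slopes $\sigma_P$ and $\sigma_Q$. Multiply these sections by maps to $S^1$ that have degree $0$ on the inner circle and degrees
$$(n,-n)\qquad\text{and}\qquad(n,n,n,n,-4n)$$
on the outer circles. This amounts to applying powers of Dehn twists along vertical annuli joining outer tori.

Let $Y_n$ be the filling along the outer boundaries of the new sections. Each $F\times S^1$ becomes a solid torus whose meridian disc is the capped-off section. Hence $Y_n\cong E(\sigma_P,\sigma_Q)\cong S^3$. On each of the seven tori, changing $n$ adds a nonzero multiple of the fiber to the slope. $\square$

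**Proof of Theorem A.** Let $K_n$ be the knot $K\subset Y_n\cong S^3$. Its complement is obtained by filling the seven $U$-cusps of $M$ along slopes that tend to infinity. Its meridian is the meridian $\mu$ of $K$.

We use Thurston's hyperbolic Dehn filling theorem ([15, Ch. 5], [3, Ch. E]) in the following form. For large $n$ the filled manifold is hyperbolic. Its holonomy $\rho_n:\pi_1M\to \mathrm{PSL}_2\mathbb C$ can be chosen to converge to the holonomy $\rho$ of $M$. Moreover, the images $\Gamma_n$ converge geometrically to $\Gamma=\rho(\pi_1M)$. In particular, every subsequential limit of elements $\gamma_n\in\Gamma_n$ lies in $\Gamma$.

Normalize so that the peripheral subgroup of $K$ fixes $\infty$ and $\mu$ acts as translation by $5$, under $\rho$ and under every $\rho_n$. Let $c_n$ be the least modulus of a nonzero lower-left matrix entry in $\Gamma_n$, and define $c_\infty$ likewise for $\Gamma$.

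An element with lower-left entry $c\ne0$ sends the horoball of height $H$ at $\infty$ to a ball of diameter $1/(H|c|^2)$. So the maximal cusp has height $1/c_n$, and $m(K_n)=5c_n$. By Lemma 2, $c_\infty=1$. Since $\rho_n\to\rho$, we get $\limsup c_n\le1$.

Suppose that $c_n\le1-\varepsilon$ along a subsequence, with $\varepsilon>0$, and choose $\gamma_n\in\Gamma_n$ realizing $c_n$. Shimizu's lemma gives $c_n\ge1/5$. The peripheral lattices converge. So, after multiplying $\gamma_n$ on both sides by peripheral translations, we may assume that $\gamma_n(\infty)$ and $\gamma_n^{-1}(\infty)$ are bounded.

The matrices $\gamma_n$ are then bounded. A subsequence converges to an element of $\Gamma$ whose lower-left entry has modulus in $[1/5,1-\varepsilon]$. This contradicts $c_\infty=1$. Hence $c_n\to1$ and $m(K_n)\to5$. $\square$

## 4. A uniform upper bound below six

As in the 6-theorem, we reduce the problem to the cusp lengths of a punctured sphere. The unweighted average of these lengths can be arbitrarily close to $6$. We use instead an average concentrated near the low-degree vertices of a Delaunay triangulation. Throughout this section, $r=5/7$.

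### 4.1. A combinatorial lemma

Triangulations may have loops and multiple edges. The degree of a vertex is the number of corners at it.

**Lemma 5.** *Let $v_0$ be a vertex of a triangulation of $S^2$. The set $B_0$ of vertices $v\neq v_0$ of degree at most $5$ is nonempty. Put $w(v)=r^{d(v,B_0)}$, where $d$ is graph distance. Then*
$$\sum_{v\ne v_0}w(v)(6-\deg v)\ \ge\ \frac2{357}\sum_{v\ne v_0}w(v).$$

*Proof.* For a vertex set $A$, put $\kappa(A)=\sum_{v\in A}(6-\deg v)$. The sum over all vertices is $12$, and each vertex contributes at most $5$. Hence $\kappa(A)\ge7$ whenever $A\supseteq B_0$. In particular $N:=|B_0|\ge2$.

Let $B_k$ be the set of vertices within distance $k$ of $B_0$. Then
$$\sum_{v\ne v_0}w(v)(6-\deg v)=(1-r)\sum_{k\ge0}r^k\kappa(B_k\setminus\{v_0\})\ge(1-r)\kappa(B_0)\ge\tfrac27N. \tag{2}$$

It remains to bound the growth of the sets $B_k$. Let $\chi(A)$ be the Euler characteristic of the subcomplex spanned by $A$. Let $t_j(A)$ count the triangles with exactly $j$ corners in $A$. The subcomplex has $(3t_3+t_2)/2$ edges, and the degrees in $A$ sum to $3t_3+2t_2+t_1$. Therefore
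$$2\chi(A)=2|A|-t_3(A)-t_2(A),\qquad t_1(A)=t_2(A)+6\chi(A)-\kappa(A). \tag{3}$$

Write $\chi_k=\chi(B_k)$ and, for $k\ge1$, $n_k=|B_k\setminus B_{k-1}|$. Let $s_k$ count the vertices of $B_k\setminus B_{k-1}$ all of whose edges lead to $B_{k-1}$.

Adding these $s_k$ vertices to $B_{k-1}$ adds $s_k$ open discs to the spanned subcomplex. The result is a subcomplex of $S^2$ with at most $N$ components. Since $N\ge2$, its Euler characteristic is at most $N$. Thus
$$\chi_{k-1}+s_k\le N. \tag{4}$$

Each other vertex of $B_k\setminus B_{k-1}$ has at least two corners lying between an edge that leads to $B_{k-1}$ and one that does not. Such corners lie in triangles counted by $t_1(B_{k-1})$, two in each. Hence
$$n_k\le t_1(B_{k-1})+s_k. \tag{5}$$

Every triangle with a corner in $B_{k-1}$ has all its corners in $B_k$. So the first identity in (3) gives
$$2\chi_k-2\chi_{k-1}\le2n_k-t_1(B_{k-1})-t_2(B_k).$$
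With (5), this yields $t_2(B_k)\le n_k+s_k+2\chi_{k-1}-2\chi_k$. Now apply (5) at level $k+1$, the second identity in (3), and (4):
$$n_{k+1}\le t_2(B_k)+6\chi_k+s_{k+1}\le n_k+(s_k+2\chi_{k-1})+(s_{k+1}+4\chi_k)\le n_k+6N.$$

Since $n_1\le5N$, we get $n_k\le(6k-1)N$. Therefore
$$\sum_v w(v)\le N\Big(1+\sum_{k\ge1}(6k-1)r^k\Big)=51N.$$
Together with (2), this proves the lemma. $\square$

### 4.2. An inequality for triangles

**Lemma 6.** *Consider a Euclidean triangle with sides $\lambda_1\ge\lambda_2\ge\lambda_3\ge1$ and opposite angles $\theta_1,\theta_2,\theta_3$. For $\{i,j,k\}=\{1,2,3\}$, put*
$$q_i=\max\{1/\lambda_i,\,4/5\}\cos\theta_i,\qquad \eta_i=q_j+q_k.$$
*If $w_1,w_2,w_3\in\{\omega,r\omega\}$ for some $\omega>0$, then $\sum_i w_i(\eta_i-1)\le0$.*

*Proof.* The law of cosines gives
$$\frac{\cos\theta_j}{\lambda_j}+\frac{\cos\theta_k}{\lambda_k}=\frac{\lambda_i}{\lambda_j\lambda_k}. \tag{6}$$

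*Case $\lambda_1\le5/4$.* Here $\eta_i=\lambda_i/(\lambda_j\lambda_k)$. So $\eta_1\le5/4<2r$, and $\eta_2,\eta_3\le\min\{1,1/\eta_1\}$. If $\eta_1\le1$, there is nothing to prove. Otherwise
$$\sum_i w_i(\eta_i-1)\le w_1(\eta_1-1)(1-2r/\eta_1)\le0.$$

*Case $\lambda_1>5/4$.* The sum equals $\sum_i W_i(q_i-\frac12)$, where $W_i=w_j+w_k$. The ratio of any two $W_i$ is at most $\frac{1+r}{2r}=\frac65$. After rescaling, we may assume that all $W_i$ lie in $[1,\frac65]$.

We have $q_1=\frac45\cos\theta_1<\frac12$, $q_2\le\cos\theta_2$ and $q_3\le\cos\theta_3$. Also $\cos\theta_3\ge\frac12$. So for some $B\in\{1,\frac65\}$, the sum is at most
$$\tfrac45\cos\theta_1+B\cos\theta_2+\tfrac65\cos\theta_3-\tfrac12\big(1+B+\tfrac65\big). \tag{7}$$

For $A,B,C>0$ we have the classical inequality
$$A\cos\theta_1+B\cos\theta_2+C\cos\theta_3\le\tfrac12\Big(\tfrac{BC}A+\tfrac{CA}B+\tfrac{AB}C\Big).$$
It follows by expanding $|\sqrt{BC/A}\,\nu_1+\sqrt{CA/B}\,\nu_2+\sqrt{AB/C}\,\nu_3|^2\ge0$, where the $\nu_i$ are the outward unit normals of the sides.

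Take $A=\frac45$ and $C=\frac65$. For $B=\frac65$, the expression (7) is at most $\frac{17}{10}-\frac{17}{10}=0$. For $B=1$, it is at most $\frac{469}{300}-\frac85<0$. $\square$

### 4.3. Punctured spheres

A *decoration* of a complete finite-area hyperbolic surface is a choice of horocycle, not necessarily embedded, about each puncture $v$. Let $\ell(v)$ be its length. A geodesic arc between punctures has *$\lambda$-length* $e^{d/2}$, where $d$ is its signed length between the horocycles. We use two standard facts; see Penner [12] and Springborn [14, §4].

1. In a decorated ideal triangle, the horocyclic arc at the corner opposite side $i$ has length $\lambda_i/(\lambda_j\lambda_k)$.
2. Every decorated surface has an ideal *Delaunay triangulation*. The $\lambda$-lengths of each of its triangles are the sides of a Euclidean triangle. The two Euclidean angles $\theta_e,\theta'_e$ opposite any edge $e$ satisfy $\theta_e+\theta'_e\le\pi$.

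**Proposition 7.** *Let $\Sigma$ be a decorated punctured sphere in which every simple geodesic arc between punctures has $\lambda$-length at least $1$. For every puncture $v_0$, there is a puncture $v\ne v_0$ with $\ell(v)\le6-\frac2{357}$.*

*Proof.* Fix $\varepsilon\in(0,1)$. Shrink the horocycle at $v_0$ until every simple arc ending there has $\lambda$-length at least $1/\varepsilon$. Take a Delaunay triangulation, and let $w$ be the weights of Lemma 5. By fact 1 and (6),
$$\ell(v)=\sum_{\text{ends of edges } e\text{ at }v}\frac{\cos\theta_e+\cos\theta'_e}{\lambda_e}. \tag{8}$$
Every numerator is nonnegative, by fact 2.

Put $p_e=1/\lambda_e$ if $e$ has an end at $v_0$, and $p_e=\max\{1/\lambda_e,4/5\}$ otherwise. To a side $e$ of a triangle, with opposite angle $\theta$, assign the number $p_e\cos\theta$. To a corner assign the sum $\eta$ of the numbers on its two adjacent sides. Since $p_e\ge1/\lambda_e$, (8) shows that $\ell(v)$ is at most the sum of $\eta$ over the corners at $v$.

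Lemma 6 applies to every triangle with no corner at $v_0$. In any other triangle, each corner not at $v_0$ is adjacent to a side ending at $v_0$, so it has $\eta\le1+\varepsilon$. Summing over triangles gives
$$\sum_{v\ne v_0}w(v)\big(\ell(v)-\deg v\big)\le C\varepsilon,$$
where $C$ is the number of corners. This number depends only on the number of punctures.

Lemma 5 and the bound $\sum_{v\ne v_0}w(v)\ge1$ now give $\min_{v\ne v_0}\ell(v)\le6-\frac2{357}+C\varepsilon$. Let $\varepsilon\to0$. $\square$

### 4.4. Proof of Theorem B

The reduction to Proposition 7 follows Agol [1, §§3–5]. Let $\overline M$ be the compact manifold with interior $M$, and let $L$ be the least length of a filling slope. Call a loop on $\partial\overline M$ *meridional* if its class is a multiple, possibly zero, of the filling slope on its torus.

We first find a compact connected planar surface $F$ with at least three boundary circles, and a map $\psi:(F,\partial F)\to(\overline M,\partial\overline M)$, with two properties:

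- **(i)** Every boundary circle maps to an essential loop, and all but at most one are meridional.
- **(ii)** No essential simple arc of $F$ maps to a path homotopic, relative to its endpoints, into $\partial\overline M$.

Suppose the filled manifold is reducible. A reducing sphere that meets the filling cores minimally gives an incompressible, boundary-incompressible planar surface in $\overline M$. It has at least three boundary circles because $M$ is hyperbolic. Property (ii) is the standard consequence of the loop theorem for two-sided essential surfaces.

Suppose instead that a core has finite order. A null-homotopy of a power of that core gives a map of a planar surface with exactly one non-meridional boundary circle. Choose such a map with the fewest boundary circles. No boundary loop is trivial, since it could be capped off. The surface is not a disc or an annulus, since $M$ is hyperbolic.

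If an arc violates (ii), homotope it into $\partial\overline M$ and cut $F$ along it. There are two cases.

- The arc joins different circles. They merge into one, and exactly one non-meridional circle remains.
- The arc joins a circle to itself. Then $F$ splits into two pieces, each with fewer boundary circles, and the class of the old circle is the sum of the two new classes. If the old circle was non-meridional, keep a piece whose new circle is non-meridional. Otherwise the new circles are both meridional or both non-meridional. If both are meridional, keep the piece containing the original non-meridional circle. If neither is, keep the other piece.

Each case contradicts minimality. So (ii) holds.

Choose an ideal triangulation of $\Sigma=\operatorname{int}F$. By (i) and (ii), we can straighten $\psi$ to a pleated map $\Sigma\to M$ [1, Lemma 4.1]. This map is 1-Lipschitz for the induced complete hyperbolic metric on $\Sigma$.

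For large $D$, the horotori at depth $D$ inside the chosen cusp neighborhoods pull back to horocycles about the punctures of $\Sigma$. Decorate $\Sigma$ by moving these horocycles a distance $D$ away from the punctures. Horocyclic lengths scale by $e^D$ in both $\Sigma$ and $M$. So by (i), $\ell(v)\ge L$ for all punctures except possibly one, which we call $v_0$.

Consider a simple geodesic arc of signed length $d$. Its segment between the depth-$D$ horocycles has length $d+2D$. By (ii), the image of this segment lifts to a path joining two distinct depth-$D$ horoballs in $\mathbb H^3$. These are at least $2D$ apart, so $d\ge0$.

Thus Proposition 7 applies, and $L\le6-\frac2{357}$. $\square$
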